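\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem*{Theorem*}{Theorem}
\newtheorem*{Corollary*}{Corollary}

\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\g{{\mathfrak g}}
\newcommand\s{{\mathfrak s}}
\newcommand\one{{\mathbf 1}}
\newcommand\eps{\varepsilon}
\newcommand\ord{\operatorname{ord}}
\newcommand\lead{\operatorname{lead}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\pr{\operatorname{pr}}
\newcommand\Fus{N^{(k)\,\nu}_{\lambda\mu}}

\begin{document}
\pagestyle{plain}

\title{Polytope rules for fusion coefficients \\ exist exactly in types $A$ and $C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The hive rule expresses tensor product multiplicities as numbers of lattice
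points in polytopes that depend linearly on the weights. We determine when the
level $k$ fusion coefficients of a simple Lie algebra have such a rule: this
happens if and only if the algebra is $\mathfrak{sl}_n$ or $\mathfrak{sp}_{2n}$.
Existence, recently proved for $\mathfrak{sl}_n$ by Fei, comes here from the
Cartier operator. In every other type we find a ray of fusion coefficients that
is not the Ehrhart function of any convex set.

For $\mathfrak{sl}_n$ we also give explicit inequalities. They contain the hive
rule as a special case, and they yield a strongly polynomial test for the
nonvanishing of a fusion coefficient.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\g$ be a complex simple Lie algebra with weight lattice $P$ and highest root
$\theta$, and let $P_k$ be the set of dominant weights $\lambda$ with
$\langle\lambda,\theta^\vee\rangle\le k$. The level $k$ fusion ring of $\g$ has a
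basis indexed by $P_k$. Its structure constants $\Fus$ are the dimensions of the
spaces of three-point conformal blocks. For large $k$, $\Fus$ is the multiplicity
of $V_\nu$ in $V_\lambda\otimes V_\mu$. For $\mathfrak{sl}_n$ the fusion
coefficients are also, after reindexing, the three-point Gromov-Witten invariants
of Grassmannians.

Tensor product multiplicities count lattice points in polytopes. For $GL_n$ one
can use the hives of \cite{KT}; this is the main theorem of Knutson, Tao and
Woodward in \cite{KTW}. Berenstein and Zelevinsky \cite{BZ} found such polytopes
for every $\g$.

Rules of the same kind at finite level have long been sought, sometimes under the
name of ``fusion bases''. They were found for $\mathfrak{sl}_2$,
$\mathfrak{sl}_3$, $\mathfrak{sl}_4$ and $\mathfrak{sp}_4$; see
\cite{BKMW,BCM,RW,Ma}. For general $\mathfrak{sl}_n$, the puzzle rule of
\cite{BKPT} leads to a sum over many polytopes \cite{FT}. The closest work to
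ours is a new preprint of Fei \cite{Fe}. It gives a single cone for each
$\mathfrak{sl}_n$, using theta bases of a Laurent phenomenon algebra and
tropicalized Pfaffians.

In this paper we settle the question for every $\g$ (theorem \ref{thm:main}).
There is such a rule for $\mathfrak{sp}_{2n}$. In contrast with \cite{BZ}, there
is none for $\mathfrak{so}_n$, $n\ge7$, or for any exceptional algebra.

Existence in type $A$ is Fei's theorem, and our argument reproves it along the
way. In that type we go on to find explicit inequalities (theorem
\ref{thm:hives}), which amount to a linear program of size $O(n^2)$. We have not
compared this cone with Fei's. In type $C$ we construct the cone and prove that
it is polyhedral, but we do not list its facets.

\subsection{Borrowed ideas}
Counting dimensions with semigroups of leading monomials is the method of
Newton-Okounkov bodies \cite{KK}. Controlling leading monomials by the trace of
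Frobenius and a product of minors is Knutson's idea \cite{Kn}; it is applied to
symbolic powers in \cite{DMN}. Our polyhedrality argument is Thurston's lemma on
integral norms \cite{Th}, with a proof along the lines of \cite{dlS}. Section
\ref{sec:none} uses the classical method of computing branching to a symmetric
subgroup on its open orbit in the flag variety.

\section{Polytope rules and folded hives}\label{sec:statements}

A {\bf polytope rule} for $\g$ consists of a lattice $\Lambda$, a rational
polyhedral cone $C\subset\Lambda\otimes\R$, and a homomorphism
$\partial:\Lambda\to P^3\times\Z$, such that
$$ \Fus=\#\{x\in C\cap\Lambda:\ \partial x=(\lambda,\mu,\nu,k)\} $$
for all $k$ and all $\lambda,\mu,\nu\in P_k$. The hive rule has this form, with
$k$ omitted and $\partial$ reading off the boundary of a hive.

\begin{Theorem}\label{thm:main}
A simple Lie algebra has a polytope rule if and only if it is isomorphic to some
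$\mathfrak{sl}_n$ or $\mathfrak{sp}_{2n}$.

For any other simple Lie algebra, let $\alpha$ be the simple root that is not
orthogonal to $\theta$, and put $\lambda=10\theta$, $\mu=6\theta-2\alpha$,
$\nu=9\theta$. Then for all $t\ge1$,
\begin{equation}\label{eq:ray}
N^{(20t)\,t\nu}_{t\lambda,\,t\mu}=\frac{2t+1+3(-1)^t}{4}.
\end{equation}
No convex set has this many lattice points in its $t$th dilate for all $t$.
\end{Theorem}

We now describe the rule for $\mathfrak{sl}_n$, $n\ge3$. Write
$\lambda,\mu,\nu\in P_k$ as weakly decreasing integer $n$-tuples with $\mu_n\ge0$
and $\sum\lambda_i+\sum\mu_i=\sum\nu_i$. (If this is impossible then $\Fus=0$.)
Put $\nu_{n+1}=\nu_1-k$, and define $\beta,c\in\Z^n$ by
\begin{align*}
\beta_{2i-1}&=\nu_i-\lambda_i, & c_{2i}&=\nu_{i+1}-\lambda_i,\\
\beta_{2i}&=\nu_{n+1-i}-\lambda_{n+1-i}, & c_{2i+1}&=\nu_{n+1-i}-\lambda_{n-i}.
\end{align*}
These are the row lengths and row overlaps of $\nu/\lambda$ drawn on a cylinder,
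with the rows taken in the folded order $1,n,2,n-1,\ldots$. The level enters only
through $c_1=\nu_1-\lambda_n-k$.

For an $n\times n$ matrix $M$ write $M_{<a,j}=\sum_{b<a}M_{bj}$, and so on. Put
\begin{align*}
\sigma_{aj}&=M_{<a,\,j-1}+M_{>a,\,j+1}-c_j &&(1\le a\le n,\ 1<j<n),\\
\tau_{aj}&=M_{a,\,<j}-M_{a+1,\,\le j} &&(1\le a<n,\ 1\le j\le n).
\end{align*}
A {\bf walk} starts in the cell $(n,2)$ and stops on reaching row $0$. From
$(a,j)$ it may step
\begin{itemize}
\item to $(a-1,j)$, at cost $M_{aj}$;
\item to $(a-1,j-1)$, at cost $0$, if $j>1$;
\item to $(a,j+1)$, at cost $\sigma_{aj}$, if $1<j<n$.
\end{itemize}
A {\bf reverse walk} is the same thing after a half-turn of the matrix. It starts
in $(1,n-1)$ and stops in row $n+1$. Its steps go to $(a+1,j)$, $(a+1,j+1)$ and
$(a,j-1)$, at the same three costs.

A {\bf folded hive} is a real matrix $M$, with row sums $\mu$ and column sums
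$\beta$, such that
\begin{enumerate}
\item[(H1)] all $M_{aj}$, $\sigma_{aj}$ and $\tau_{aj}$ are nonnegative;
\item[(H2)] $\sigma_{aj}+\tau_{aj}\ge M_{a+1,j+1}$ for $a<n$ and $1<j<n$;
\item[(H3)] every walk costs at least $c_1$, and every reverse walk costs at
least $c_n$.
\end{enumerate}
All of these conditions are linear in $(M,\lambda,\mu,\nu,k)$.

\begin{Theorem}\label{thm:hives}
For $\mathfrak{sl}_n$, the coefficient $\Fus$ is the number of integral folded
hives.
\end{Theorem}

For example, take $\lambda=\mu=(2,1,0)$ and $\nu=(3,2,1)$, so that
$\beta=(1,1,1)$ and $c=(3-k,0,0)$. The integer matrices satisfying (H1) are
$$\begin{pmatrix}1&0&1\\0&1&0\\0&0&0\end{pmatrix}\quad\text{and}\quad
\begin{pmatrix}1&1&0\\0&0&1\\0&0&0\end{pmatrix}.$$
Both satisfy (H2), and their cheapest walks cost $1$ and $0$. So the coefficient
is $1$ at level $2$, and $2$ at higher levels.

To recover the main theorem of \cite{KTW}, take partitions with at most $n/2$
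parts, $n$ even, and $k$ large. The even columns of $M$ vanish and
$c_1,c_n\le0$, so (H2) and (H3) follow from (H1). Condition (H1) then says that
$M_{a,2i-1}$ is the number of $a$s in row $i$ of a Littlewood-Richardson tableau.
Equivalently, the numbers $\sum_{l\le i}(\lambda_l+M_{\le a,\,2l-1})$, for
$0\le a\le i\le n/2$, form a hive; see the appendix to \cite{Bu}.

\begin{Corollary*}
Given $n,k,\lambda,\mu,\nu$, one can decide in strongly polynomial time whether
the $\mathfrak{sl}_n$ coefficient $\Fus$ is nonzero.
\end{Corollary*}

\begin{proof}
Belkale's saturation theorem \cite{Be} says that, when $\lambda+\mu-\nu$ is in
the root lattice, $\Fus\ne0$ if and only if
$N^{(tk)\,t\nu}_{t\lambda,t\mu}\ne0$ for some $t\ge1$. By theorem
\ref{thm:hives}, this holds if and only if a real folded hive exists.

Every walk costs at least $c_1$ if and only if there are reals $p_{aj}$, with
$p_{0j}=0$ and $p_{n2}\ge c_1$, that drop along each step by at most its cost.
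The same goes for reverse walks. So we must test the feasibility of $O(n^2)$
inequalities in $O(n^2)$ unknowns, with bounded integer coefficients on the
unknowns. Tardos's algorithm \cite{Ta} does this in strongly polynomial time.
\end{proof}

The two theorems use only one fact about fusion coefficients. Let
$\alpha_1,\ldots,\alpha_r$ be the simple roots, let $\alpha_0=-\theta$, and let
$e_i$ be a root vector for $\alpha_i$. Put
$\lambda(i)=\langle\lambda,\alpha_i^\vee\rangle$ for $i>0$, and
$\lambda(0)=k-\langle\lambda,\theta^\vee\rangle$.

\begin{Theorem*}[Walton's formula; {\cite[Theorem 6.2 and the remark after it]{FF}}]
For $\lambda,\mu,\nu\in P_k$,
\begin{equation}\label{eq:walton}
\Fus=\dim\big\{v\in V_\mu\text{ of weight }\nu-\lambda:\
e_i^{\lambda(i)+1}v=0\text{ for }0\le i\le r\big\}.
\end{equation}
\end{Theorem*}

\section{Recognizing a polyhedral semigroup}\label{sec:cartier}

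Fix a monomial order on $\Q[x_1,\ldots,x_m]$, write $\lead f$ for the leading
monomial of $f$, and let $\one=(1,\ldots,1)$. A {\bf chart} is a system of
generators $y_1,\ldots,y_m$ of the fraction field such that the $x_j$ are Laurent
polynomials in the $y$s, with constant Jacobian. A {\bf degree of size $\kappa$}
is the total degree in some $\kappa$ of the variables of a chart.

Fix degrees $\deg_1,\ldots,\deg_s$ of sizes $\kappa=(\kappa_1,\ldots,\kappa_s)$.
They may come from different charts. Consider the semigroup
$$ S=\{(M,d)\in\Z^m\times\Z^s:\ \text{some }f\text{ has }\lead f=x^M
\text{ and }\deg_if\le d_i\text{ for all }i\}, $$
and put $\omega=(\one,\kappa+\one)$.

\begin{Proposition}\label{prop:cone}
Suppose that for some $h\ge1$ there is a polynomial $F$ with
$$\lead F=(x_1\cdots x_m)^h,\qquad \deg_iF<h(\kappa_i+1)\ \text{ for all }i.$$
Then $S$ is cut out of $\Z^{m+s}$ by finitely many inequalities $\ell\ge0$, where
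each $\ell$ is an integral linear form with $\ell(\omega)=1$.
\end{Proposition}

\begin{proof}
Let $C$ be the closed convex cone spanned by $S$. The polynomials $x_j$ give
elements $u_j\in S$, and the polynomial $1$ shows that the last $s$ unit vectors
$u_i'$ lie in $S$. Together these form a basis of $\Z^{m+s}$. For small
$\epsilon>0$ the hypothesis gives
$$\omega=\frac{1-\epsilon}{h}\,(h\one,\deg F)+\epsilon\sum_j u_j+\sum_i t_iu'_i
\qquad\text{with all }t_i>0.$$
So $\omega$ is interior to $C$.

{\em If a lattice point $g$ is interior to $C$, then $g-\omega\in S$.} Write
$g-\omega=(M,d)$. Choose finitely many elements of $S$ that generate the lattice
and span a cone with $g$ in its interior. Represent them by monic polynomials.
For each large prime $p$, the point $pg-\omega$ is a nonnegative integer
combination of these elements. Let $f$ be the corresponding product of
polynomials, reduced mod $p$. Then
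$$\lead f=x^{p(M+\one)-\one},\qquad \deg_if+\kappa_i<p(d_i+\kappa_i+1).$$

Let $\Tr$ be the $\mathbb F_p$-linear map that sends $x^{pA-\one}$ to
$x^{A-\one}$ and kills all other monomials. The map
$f\,dx_1\cdots dx_m\mapsto\Tr(f)\,dx_1\cdots dx_m$ is the Cartier operator, which
does not depend on coordinates \cite[\S1.3]{BK}. Our charts have constant
Jacobians, so for large $p$ the map $\Tr$ has the same formula in each of them.
Hence $\deg_i\Tr f+\kappa_i\le(\deg_if+\kappa_i)/p$, which gives
$\deg_i\Tr f\le d_i$. Also $\lead\Tr f=x^M$, because $\Tr$ preserves the order of
the monomials it does not kill.

The product $f$ has $O(p)$ nonconstant factors, so the ordinary degree of $\Tr f$
is bounded independently of $p$. On polynomials of that bounded degree, the
conditions ``the leading term is $x^M$ and $\deg_i\le d_i$ for all $i$'' form a
finite system of linear equations over $\Q$. We have solved it modulo all large
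primes, so it has a rational solution. This proves the claim.

{\em The cone $C$ is polyhedral.} Adding $\omega$ to a lattice point of $C$ makes
it interior, so the claim gives $S=C\cap\Z^{m+s}$. Put
$\phi(g)=\max\{t\in\R:g-t\omega\in C\}$. This function is finite, concave and
positively homogeneous, and $\phi(g+t\omega)=\phi(g)+t$. It takes integer values
on the lattice, since a lattice point with $0<\phi(g)<1$ would contradict the
claim.

Suppose $\phi$ is differentiable at $v$, with derivative $\ell$, and take lattice
points $v_j$ with $v_j/j\to v$. For a lattice vector $u$, the integer
$\phi(v_j+u)-\phi(v_j)$ lies between the values on $u$ of supergradients of
$\phi$ at $(v_j+u)/j$ and at $v_j/j$. Both values tend to $\ell(u)$. So $\ell$ is
integral. The derivatives of $\phi$ are bounded, so there are only finitely many
of them. Their minimum equals $\phi$ on a dense set, and hence everywhere.
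\end{proof}

The next lemma is needed only for theorem \ref{thm:hives}. It says that certain
degree bounds can be imposed one at a time.

\begin{Lemma}\label{lem:min}
In the situation of proposition \ref{prop:cone}, call some of the degrees
{\bf short} and the rest {\bf long}. Suppose that some $F_0$ has
$\lead F_0=x_1\cdots x_m$, short degrees at most $\kappa_i$, and long degrees at
most $\kappa_i+1$. If $(M,d),(M,d')\in S$, and $d,d'$ agree in the long
coordinates, then $(M,\min(d,d'))\in S$.
\end{Lemma}

\begin{proof}
Each $u'_i$ lies in $S$, and so does $\omega-\sum_{i\text{ short}}u'_i$. Thus for
each $\ell$, the nonnegative integers $\ell(u_i')$ with $i$ short add up to at
most $1$. So $\ell$ involves at most one short coordinate. Its value at
$(M,\min(d,d'))$ therefore equals its value at $(M,d)$ or at $(M,d')$.
\end{proof}

\section{Types $A$ and $C$ have polytope rules}\label{sec:AC}

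Let $G$ be $SL_n$ or $Sp_{2n}$, with $n\ge2$. Its maximal unipotent subgroup $U$
consists of the matrices
$$X\qquad\text{or}\qquad\begin{pmatrix}X&ZX^{-T}\\0&X^{-T}\end{pmatrix}$$
respectively, with $X$ upper unitriangular and $Z$ symmetric. The entries
$x_{aj}$ ($a<j$) and $z_{aj}$ ($a\le j$) are coordinates on $U$. They correspond
to the roots $\eps_a-\eps_j$ and $\eps_a+\eps_j$. Order monomials first by the
grading that gives $x_{aj}$ degree $j-a$ and $z_{aj}$ degree $0$. Break ties
lexicographically, reading $X$ and then $Z$ row by row.

For a positive root $\gamma$ with root subgroup $u_\gamma(t)$, the {\bf left} and
{\bf right $\gamma$-degrees} of $f\in\Q[U]$ are the degrees in $t$ of
$f(u_\gamma(t)u)$ and of $f(u\,u_\gamma(t))$. Since $U$ is the product of its
root subgroups in any order, these are degrees of size $1$.

Realize $V_\mu$ as the functions on $G$ that transform on the left by the
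character $\mu$ of the opposite Borel subgroup, with $G$ acting on the right.
Restriction to $U$ identifies $V_\mu$ with the polynomials whose left
$\alpha_i$-degree is at most $\mu(i)$ for $1\le i\le r$. (This is dual to the
usual presentation of $V_\mu^*$ by its lowest weight vector.) A monomial has
weight $\mu$ minus the sum of the roots of its variables.

The idea is to move the roots $\alpha_0,\ldots,\alpha_r$ by the Weyl group until
all their coroots have height $\pm1$ or $\pm2$. Let $\Pi$ be the graph on
$\{1,\ldots,n\}$ with edges
$$E_1=\{1,2\},\qquad E_j=\{j-1,j+1\}\quad(1<j<n).$$
It is the path $\ldots,5,3,1,2,4,\ldots$. Let $w(1),\ldots,w(n)$ list its
vertices in order from $n$ to $n-1$, and let $\gamma_i$ be the positive one of
$\pm w\alpha_i$. Then $\gamma_1,\ldots,\gamma_{n-1}$ are the roots given by the
edges of $\Pi$. In type $A$, $\gamma_0=\eps_{n-1}-\eps_n$. In type $C$,
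$\gamma_0=2\eps_n$ and $\gamma_n=2\eps_{n-1}$.

Put $d_i=\lambda(i)$ if $w\alpha_i$ is positive, and $d_i=\nu(i)$ otherwise.
Apply $w$ to (\ref{eq:walton}), and use $\mathfrak{sl}_2$ theory to reverse the
negative roots. We find that $\Fus$ is the dimension of the space of polynomials
of weight $w(\nu-\lambda)$ with left $\alpha_i$-degrees at most $\mu(i)$ and
right $\gamma_i$-degrees at most $d_i$.

This dimension is the number of leading monomials of the space, and all the
bounds are linear in $(\lambda,\mu,\nu,k)$. Passing to a weight component does
not raise any of the degrees. So we obtain a polytope rule as soon as proposition
\ref{prop:cone} applies to these $2r+1$ degrees.

\begin{Proposition}\label{prop:F}
There is an $F\in\Q[U]$ whose leading monomial is the $(n+1)$st power of the
product of all the variables, and whose $2r+1$ degrees are all at most $2n+1$.
\end{Proposition}

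\begin{proof}
For $I\subset\{1,\ldots,n\}$, let $\Delta_I$ be the minor of $X$ on the first
$|I|$ rows and the columns $I$. Its leading monomial is its diagonal. Let
$\Delta^-_I$ be $\Delta_{I^c}$ in type $A$. In type $C$ let it be the minor of
$ZX^{-T}$ on the first $|I|$ rows and the columns $I$. Then $\Delta_I$ and
$\Delta_I^-$ are extremal weight vectors, of weights $\pm\sum_{i\in I}\eps_i$.

In type $C$, the Cauchy-Binet and Jacobi formulas give
$$\Delta_I^-=\sum_{|J|=|I|}\pm\det Z_{[1,|I|],\,J}\ \det X_{J^c,\,I^c}.$$
In our grading the unique top term has $J^c=[1,n-|I|]$. So $\lead\Delta_I^-$ is
$\lead\Delta_{I^c}$ times the product of the $z_{aj}$ with $j-a=n-|I|$.

Given an ordering of $\{1,\ldots,n\}$, take the product of $\Delta_I\Delta_I^-$
over its $n$ nonempty initial segments $I$. Call this product $F_0$ for the
standard ordering, and $F_1$ for the ordering $w$. In both leading monomials,
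each $z_{aj}$ occurs once. Each $x_{aj}$ occurs once too, as follows.
\begin{itemize}
\item For $F_0$, the diagonals of the $\Delta_{[s,n]}$, $2\le s\le n$, are the
superdiagonals of $X$.
\item For $F_1$, cutting an edge of $\Pi$ leaves the sets $\{s,s+2,\ldots\}$ and
$[1,s-1]\cup\{s+1,s+3,\ldots\}$, for $2\le s\le n$. Their diagonals run in steps
of $(1,2)$ from the cells $(1,s)$ and $(s-1,s-1)$. These lines cover each cell
above the main diagonal exactly once.
\end{itemize}

An extremal vector of weight $\chi$ has right $\gamma$-degree
$\max(0,-\langle\chi,\gamma^\vee\rangle)$. So the right $(\eps_i-\eps_j)$-degree
of the product is the distance between $i$ and $j$ in the ordering. Its right
$2\eps_i$-degree is the position of $i$, counted from the end. Finally, let
$\rho$ be the sum of the fundamental weights. Then $F_1\in V_{2\rho}$, and
$F_0\in V_\rho$ because $\Delta_{[1,s]}=1$ on $U$. We get the following degrees:
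$$\begin{array}{c|ccc}
&\text{right }\gamma_0&\text{right }\gamma_i\ (i>0)&\text{left }\alpha_i\\ \hline
F_0&1&\le2&\le1\\
F_1&\le n&1&\le2
\end{array}$$
So $F=F_0^nF_1$ has the required properties.
\end{proof}

Proposition \ref{prop:cone}, with $h=n+1$, now gives the existence half of
theorem \ref{thm:main}.

\section{The other types have none}\label{sec:none}

Assume that $\g$ is not of type $A$ or $C$. Let $G$ be the simply connected
group, with standard Borel subgroup $B$. Exactly one simple root $\alpha$ is not
orthogonal to $\theta$. It is long, and $\langle\theta,\alpha^\vee\rangle=1$.

Let $K$ be the centralizer of the involution $\iota=\theta^\vee(-1)$. It is
connected, and its simple roots are the $\alpha_i\ne\alpha$, including
$\alpha_0$. The copy $\s$ of $\mathfrak{sl}_2$ belonging to $\theta$ is a direct
factor of its Lie algebra, so we have a map $K\to SO(\s)$. Let $L_t$ be the
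irreducible representation of $SO(\s)$ of dimension $2t+1$.

Write $N(t)$ for the left side of (\ref{eq:ray}), and compute it by
(\ref{eq:walton}). For $\alpha_i\ne\alpha$ the condition is $e_iv=0$. For
$\alpha_i=\alpha$ it is $e_i^{10t+1}v=0$. This last condition is automatic,
because $\alpha$ is long and $\langle t\mu,\theta^\vee\rangle=10t$. Since $v$ has
weight $t\alpha_0$, we get
$$N(t)=\dim\operatorname{Hom}_K(V_{t\mu},L_t).$$

A {\bf covariant of weight $\chi$} is a regular map $\eta$ from $G$ to a
$K$-module such that $\eta(hgb)=\chi(b)\,h\eta(g)$ for $h\in K$ and $b\in B$. By
Borel-Weil, $N(t)$ is the dimension of the space of $L_t$-valued covariants of
weight $t\mu$.

Let $\pr:\g\to\s$ be the orthogonal projection. The root vectors $e_\theta$ and
$e_{\theta-\alpha}$ span a $B$-stable plane, so
$$\xi_1(g)=\pr(ge_\theta),\qquad \xi_2(g)=[\xi_1(g),\pr(ge_{\theta-\alpha})],
\qquad \xi_3=[\xi_1,\xi_2]$$
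are $\s$-valued covariants. They are pairwise orthogonal, and their weights are
$\chi_1=\theta$, $\chi_2=2\theta-\alpha$ and $\chi_3=\chi_1+\chi_2=\mu/2$. Put
$q_i=(\xi_i,\xi_i)$.

\begin{Lemma}\label{lem:G2}
There is a $g_0\in G$ such that for each $i$, $q_i(g_0)\ne0$ and the group
$K\cap g_0Bg_0^{-1}$ does not fix $\xi_i(g_0)$.
\end{Lemma}

\begin{proof}
The group $G$ has a subgroup $G'$ of type $G_2$ whose long root subgroups are
long root subgroups of $G$. Indeed, either $G=G_2$ or its diagram contains $B_3$
or $D_4$, and we have $G_2\subset Spin_7\subset Spin_8$. After conjugating we may
assume that $\s$ belongs to a long root of $G'$. Then $\iota\in G'$, with
centralizer $K'=(SL_2\times SL_2)/\pm1\subset K$.

All involutions in $G'$ are conjugate, so $\iota$ inverts a maximal torus $T'$ of
$G'$. Let $B'\supset T'$ be a Borel subgroup of $G'$. Since $\iota$ takes $B'$ to
its opposite, $K'\cap B'$ is the $2$-torsion subgroup $A\cong(\Z/2)^2$ of $T'$.
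As $\dim K'=6=\dim G'/B'$, the $K'$-orbit of $B'$ is dense in the flag variety of
$G'$.

The kernel of $K'\to SO(\s)$ is a copy of $SL_2$. Its only involution is $\iota$,
which is not in $T'$. So $A$ acts on $\s$ as a Klein four-group. It has three
orthogonal nonisotropic eigenlines, and it fixes no nonzero vector.

Let $e,e'$ be $T'$-root vectors for the highest and second highest roots of $B'$.
These are long roots at $60^\circ$. We claim that $\pr$ is injective on their
span. This is an open, $K'$-invariant condition on $B'$, so it is enough to check
it for one Borel subgroup of $G'$. Take the long-root $\mathfrak{sl}_3$, with
$\s$ as its upper left block. The plane $\{v\otimes\psi:\psi(v)=0\}$ is conjugate
to the span of $e,e'$, and $\pr$ is injective on it for $v=(1,0,1)$. This proves
the claim. Since $\pr(e)$ and $\pr(e')$ are eigenvectors of $A$, they lie on two
different eigenlines.

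Finally, $e$ and $e'$ are long root vectors for a maximal torus of $G$ containing
$T'$. Outside type $A$, the Weyl group is transitive on ordered pairs of long
roots at $60^\circ$. So some $g_0$ takes the standard torus to this one, and
$e_\theta,e_{\theta-\alpha}$ to multiples of $e,e'$. Then
$A\subset K\cap g_0Bg_0^{-1}$, and the $\xi_i(g_0)$ span the three eigenlines of
$A$.
\end{proof}

\begin{Proposition}\label{prop:ray}
$N(t)=\big(2t+1+3(-1)^t\big)/4$.
\end{Proposition}

\begin{proof}
A symmetric subgroup has finitely many orbits on $G/B$ \cite{Sp}, so some double
coset $Kg_1B$ is open and dense. By lemma \ref{lem:G2}, no $q_i$ vanishes on it.
So the $\xi_i(g_1)$ form an orthogonal basis of $\s$. The group
$H=K\cap g_1Bg_1^{-1}$ acts on $\xi_i(g_1)$ by the character
$h\mapsto\chi_i(g_1^{-1}hg_1)$. Hence its image in $SO(\s)$ lies in the Klein
four-group $V$ of this basis.

Suppose the image is a proper subgroup of $V$. Then it fixes some $\xi_i(g_1)$,
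so $f(hg_1b)=\chi_i(b)$, for $h\in K$ and $b\in B$, is a well-defined rational
function on $G$. Its square is a nonzero multiple of $q_i$. As $G$ is normal, $f$
is regular, and $f(g_0)\ne0$. For $a\in K\cap g_0Bg_0^{-1}$ we then have
$$f(g_0)=f(ag_0)=\chi_i(g_0^{-1}ag_0)f(g_0).$$
So $a$ fixes $\xi_i(g_0)$, contradicting lemma \ref{lem:G2}. Hence $H$ maps onto
$V$.

A covariant of weight $t\mu=2t\chi_3$ is determined by its value at $g_1$, and
this value is fixed by $H$. So $N(t)\le\dim L_t^V$. Conversely, the
$V$-invariants in $\operatorname{Sym}^t\s$ are spanned by the values at $g_1$ of
$$\xi_1^a\,\xi_2^b\,\xi_3^c\ q_1^{\,t-(a+c)/2}\,q_2^{\,t-(b+c)/2},\qquad
a+b+c=t,\quad a\equiv b\equiv c\pmod 2.$$
These are covariants of weight $t\mu$, and $L_t$ is a quotient of
$\operatorname{Sym}^t\s$. So $N(t)=\dim L_t^V$. Each of the three involutions in
$V$ has trace $(-1)^t$ on $L_t$, and the formula follows.
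\end{proof}

We can now finish the proof of theorem \ref{thm:main}. We have
$$N(1)=0,\qquad N(2)=2,\qquad N(3)=1,\qquad N(6)=4.$$
Suppose that $Q$ is convex and that $tQ$ has $N(t)$ lattice points for all $t$. A
polytope rule would provide such a $Q$, namely the fiber of its cone over
$(\lambda,\mu,\nu,20)$. Let $x,y$ be the lattice points of $2Q$, and let $z$ be
the lattice point of $3Q$. The four lattice points of $6Q$ must be $3x$, $2x+y$,
$x+2y$ and $3y$, so $2z$ is one of these. In each case $x$ or $y$ is divisible by
$2$. Then $Q$ contains a lattice point, contradicting $N(1)=0$. \qed

\section{Folded hives count fusion coefficients}\label{sec:hives}

We work with polynomials in a generic $n\times n$ matrix $(x_{aj})$, with columns
$v_1,\ldots,v_n$. All polynomials in this section are homogeneous in each row and
in each column.

Given a set $I$ of columns and $l\in I$, substitute
$v_l=y+\sum_{i\in I\setminus l}t_iv_i$ into $f$, where $y$ is a new column of
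variables. Let $\ord_If$ be the lowest degree in $y$ that occurs. It does not
depend on $l$, since it is the $(y)$-adic order of $f$ in
$\Q[x,y,t^{\pm1}]/(y-\sum_{i\in I}t_iv_i)$. It is additive on products, and it is
positive on a minor whose column set contains $I$. We will also set the bottom
entries of some columns to zero. The same definition then applies, provided $v_l$
is one of the longest columns in $I$ and $y$ has the same length.

Put $E_n=\{n-1,n\}$, which closes the path $\Pi$ of section \ref{sec:AC} into a
cycle. Let $J$ be the set of polynomials with $\ord_{E_j}\ge c_j$ for $1<j<n$.
Call $f$ {\bf $a$-invariant} if it is unchanged when a multiple of row $a$ is
added to row $a+1$.

The polynomials with row degrees $\mu$ that are $a$-invariant for all $a<n$ form
a copy of $V_\mu$. If $f$ has degree $\beta_j$ in $v_j$, then substituting
$v_j+tv_i$ for $v_j$ gives a polynomial of degree $\beta_j-\ord_{\{i,j\}}f$ in
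$t$. Put the columns in the folded order. Then (\ref{eq:walton}) says that $\Fus$
is the dimension of the space $W$ of those $f\in J$, with row degrees $\mu$ and
column degrees $\beta$, such that
\begin{equation}\label{eq:short}
\ord_{E_1}f\ge c_1,\qquad \ord_{E_n}f\ge c_n,\qquad
f\text{ is $a$-invariant for each }a<n.
\end{equation}

List the cells as $(n,1),(n,2),\ldots,(n,n),(n-1,1),\ldots$, and use the graded
reverse lexicographic order. Thus, of two monomials of equal degree, the larger
has the smaller exponent in the first cell where they differ. We will show that
the leading monomials of $W$ are the $x^M$ with $M$ an integral folded hive.

A {\bf corner degree} is the total degree in the variables of a northwest
rectangle. Call $f$ {\bf pointed at $M$} if it contains $x^M$ and has the same
corner degrees as $x^M$. This implies $\lead f=x^M$. A minor is pointed at its
diagonal. Since the row and column degrees are fixed, a half-turn of the matrix
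preserves pointedness. It also preserves the definitions of $J$ and $\sigma$, if
we reverse $c$.

\begin{Lemma}\label{lem:combine}
Let $f,f'\in J$ both have leading monomial $x^M$. Then some $f''\in J$ with
leading monomial $x^M$ satisfies each of the $n+1$ conditions in (\ref{eq:short})
that $f$ or $f'$ satisfies. If $f$ or $f'$ is pointed, $f''$ can be taken to be
pointed.
\end{Lemma}

\begin{proof}
For each edge $E_j$, consider the degree in $t$ after adding $t$ times its
earlier column to its later column. For each $a<n$, consider the degree in $t$
after adding $t$ times row $a$ to row $a+1$. These are degrees of size $1$. For
example, for $v_l\mapsto v_l+tv_i$ we replace $x_{al}$ by
$x_{al}-x_{ai}x_{1l}/x_{1i}$ for $a>1$, and take the degree in $x_{1l}$. Include
the corner degrees as well. Call the degrees for $E_2,\ldots,E_{n-1}$ long, and
all the others short.

Partition the cells into maximal progressions with step $(1,1)$, and let $F_0$ be
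the product of the minors with these diagonals. Define $F_1$ in the same way with
step $(1,2)$. Both have leading monomial $\prod x_{aj}$. The short degrees of
$F_0$ equal their sizes. The long degrees are $2$ for $F_0$ and $1$ for $F_1$. So
proposition \ref{prop:cone} applies to $F_0^{h-1}F_1$ for large $h$, and lemma
\ref{lem:min} applies to $F_0$. Take the homogeneous component containing $x^M$
of the polynomial that lemma \ref{lem:min} provides.
\end{proof}

We may therefore treat the conditions in (\ref{eq:short}) separately. Let
$\delta_{aj}$ be the least cost of walking from $(a,j)$ to row $0$. Then
$\delta_{0j}=0$ and, omitting any forbidden steps,
\begin{equation}\label{eq:delta}
\delta_{aj}=\min(\delta_{a-1,j}+M_{aj},\ \delta_{a-1,j-1},\
\delta_{a,j+1}+\sigma_{aj}).
\end{equation}

\begin{Lemma}\label{lem:peel}
If $f\in J$ has leading monomial $x^M$, then all $\sigma_{aj}\ge0$, and
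$\ord_{E_1}f\le\delta_{n2}$.
\end{Lemma}

\begin{proof}
Go through the cells in order. At $(a,j)$, divide by $x_{aj}^{M_{aj}}$ and then
set $x_{aj}=0$. By our choice of monomial order, each division is possible, and
we end with a nonzero constant. Computing $\ord_I$ with $l=\max I$ shows that
\begin{itemize}
\item[$(*)$] $\ord_I$ can decrease only at a division in column $\max I$, and
then by at most the exponent divided out.
\end{itemize}

For $j\ge2$, let $g$ be the polynomial just after the division at $(a,j-1)$, and
put $p_{aj}=\ord_{[1,j]}g$. Also put $p_{a1}=M_{\le a,1}$ and $p_{0j}=0$. We
check that $p$ drops along each step by at most its cost.

First, $p_{aj}\le p_{a-1,j}+M_{aj}$ by $(*)$.

Next, $v_{j-1}$ is still one of the longest columns for $g$, so we may compute
orders with $l=j-1$. Setting $t_j=0$ gives $p_{aj}\le\ord_{[1,j-1]}g$. By $(*)$
this is at most $p_{a-1,j-1}$.

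Finally let $1<j<n$. The degree of $g$ in $v_{j-1}$ is $b=M_{<a,j-1}$, so $(*)$
gives
$$b\ \ge\ \ord_{E_j}g\ \ge\ c_j-M_{>a,j+1}\ =\ b-\sigma_{aj}.$$
In particular $\sigma_{aj}\ge0$. Substitute
$v_{j-1}=y+sv_{j+1}+\sum_{i\le j,\,i\ne j-1}t_iv_i$ into $g$. Every term has
degree $b$ in $(y,s,t)$, degree at least $p_{aj}$ in $(y,s)$, and degree at least
$b-\sigma_{aj}$ in $(y,t)$. So it has degree at least $p_{aj}-\sigma_{aj}$ in
$y$. With $(*)$ this gives $p_{aj}\le p_{a,j+1}+\sigma_{aj}$.

Hence $\ord_{E_1}f\le p_{n2}\le\delta_{n2}$.
\end{proof}

In the next two lemmas, $M$ is a nonnegative integer matrix with all
$\sigma_{aj}\ge0$.

\begin{Lemma}\label{lem:build}
Some $f\in J$ has $\lead f=x^M$ and $\ord_{E_1}f\ge\delta_{n2}$.
\end{Lemma}

\begin{proof}
A {\bf segment} is a nonempty connected subset of the path $\Pi$. A segment that
contains $j-1$ and $j$ contains all of $[1,j]$. For a multiset $D$ of segments,
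let $\tilde p_j$ be the number of its segments that contain $[1,j]$, and
$\tilde c_j$ the number that contain $E_j$. A {\bf $D$-product} is a product of
minors whose column sets are the segments of $D$.

We show by induction on $a$ that the part of $x^M$ in the first $a$ rows is the
leading monomial of a linear combination of $D$-products in those rows, where
each $D$ satisfies
$$\tilde p_j\ge\delta_{aj}\quad(1\le j\le n),\qquad
\tilde c_j\ge c_j-M_{>a,j+1}\quad(1<j<n).$$
For $a=0$ the polynomial $1$ will do, since $\sigma_{1j}\ge0$. The case $a=n$
proves the lemma.

For the inductive step, write $p_j=\delta_{aj}$, $m_j=M_{aj}$, $b_j=M_{<a,j}$ and
$C_j=c_j-M_{>a,j+1}$. All costs are nonnegative, so (\ref{eq:delta}) and
induction on $a$ give $p_1\ge\cdots\ge p_n\ge p_{n+1}:=0$. Also, by
(\ref{eq:delta}),
\begin{equation}\label{eq:east}
p_j-p_{j+1}\le b_{j-1}-C_j\qquad(1<j<n).
\end{equation}
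Call $D$ {\bf admissible} if each $j$ lies in exactly $b_j$ of its segments and
$$\tilde p_j\ge\max(p_j-m_j,\,p_{j+1})\quad(1\le j\le n),\qquad
\tilde c_j\ge C_j-m_{j+1}\quad(1<j<n).$$
By (\ref{eq:delta}), the polynomial for $a-1$ uses only admissible $D$. For
$1<j<n$, the number of segments of such a $D$ with largest element $j-1$ is
$$R_j=b_{j-1}-\tilde c_j-\tilde p_j+\tilde p_{j+1}.$$

{\em Straightening.} A product of two minors with column sets $S\cup T$ and
$S\cap T$ is a linear combination of products with column sets $S$ and $T$. To
see this, write $v_S=\bigwedge_{i\in S}v_i$. Comultiplying the second factor of
$v_S\otimes v_T$, and wedging $|T\setminus S|$ of its vectors into the first,
gives $\pm v_{S\cup T}\otimes v_{S\cap T}$.

If neither of $S,T$ contains the other, this exchange lowers the sum of the
squares of the sizes. So we may assume that no such exchange takes any of our $D$
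to another admissible multiset of segments. (We allow $S\cap T=\emptyset$, which
cuts a segment in two.) Each $D$ then has three properties.

(i) {\em For $1<j<n$, either $\tilde c_j=C_j-m_{j+1}$ or
$\tilde c_j=\tilde p_{j+1}$.} Otherwise some segment contains $E_j$ but not $j$,
and we can cut it at $E_j$.

(ii) {\em If a segment $A$ strictly contains $[1,j]$ and omits $j+1$, then every
segment $B$ with largest element $j$ equals $[1,j]$.} Otherwise we can exchange
$A,B$ for $[1,j]$ and $B\cup(A\setminus[1,j])$. This changes none of the counts.

(iii) {\em $\tilde p_j\le p_j$ for $j\ge2$.} Suppose $j$ is the least
counterexample. Among the segments containing $[1,j]$, choose $A$ so that
$l=\max\{i:[1,i]\subset A\}$ is least. For $j\le i\le l$ we have
$\tilde p_i=\tilde p_j>p_i$, so admissibility allows these counts to drop by one.
Let $A'=A\cap\{j,j+2,\ldots\}$. If $j=2$ or $\tilde c_{j-1}>C_{j-1}-m_j$, we can
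cut $A$ into $A\setminus A'$ and $A'$. Otherwise $\tilde c_{j-1}\le C_{j-1}$, and
(\ref{eq:east}) gives
$$R_{j-1}>b_{j-2}-C_{j-1}-p_{j-1}+p_j\ge0.$$
So some segment $B$ has largest element $j-2$, and we can exchange $A,B$ for
$A\setminus A'$ and $B\cup A'$. This changes only
$\tilde p_j,\ldots,\tilde p_l$. Either way we have a contradiction.

{\em Adding row $a$.} For $j\ge2$ put $d_j=p_j-\tilde p_j$, so that
$0\le d_j\le m_j$. For $1<j<n$ put $s_j=\max(0,\,C_j-\tilde c_j-d_{j+1})$, so
that $s_j+d_{j+1}\le m_{j+1}$. We want to append $j$ to $d_j$ copies of
$[1,j-1]$, and to append $j+1$ to $s_j$ further segments with largest element
$j-1$.

There are enough segments for this. For $1<j<n$, (\ref{eq:east}) gives
$$R_j-d_j=b_{j-1}-p_j-\tilde c_j+\tilde p_{j+1}\ \ge\ C_j-\tilde c_j-d_{j+1}.$$
In the first case of (i), the right side is $m_{j+1}-d_{j+1}\ge0$. In the second
case, the left side is $b_{j-1}-p_j\ge\tilde p_{j-1}-p_j\ge0$. So
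$R_j\ge d_j+s_j$. By (ii), the number of copies of $[1,j-1]$ is $R_j$ or
$\tilde p_{j-1}-\tilde p_j$, and it is the latter if $j=n$. Both numbers are at
least $d_j$.

In each $D$-product, enlarge the chosen minors by row $a$ and the appended
column. Then multiply by entries of row $a$ until each column $j$ has gained
degree $m_j$. The new multiset satisfies the inequalities required for $a$. Each
appended column comes last in its minor. So the new product is
$\prod_jx_{aj}^{m_j}$ times the old one, plus terms whose part in row $a$ is
smaller. The same linear combination of the new products therefore has the
required leading monomial.
\end{proof}

\begin{Lemma}\label{lem:rows}
Some element of $J$ is pointed at $M$. For a given $a<n$, there is an
$a$-invariant such element if and only if the inequalities $\tau_{aj}\ge0$ and
{\rm(H2)} hold for this $a$.
\end{Lemma}

\begin{proof}
Regard $M$ as a multiset of cells. Since $\sigma\ge0$, K\"onig's theorem lets us
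link $\max(c_j,0)$ cells of column $j-1$ to distinct, strictly lower cells of
column $j+1$, for each $1<j<n$. The links join the cells into chains. The product
of the minors having these chains as diagonals lies in $J$ and is pointed at $M$.

Now fix $a$, and put $\pi_j=c_j-M_{<a,j-1}-M_{>a+1,j+1}$. Then (H2) reads
$\tau_{aj}\ge\pi_j$.

Suppose the inequalities hold. Choose the links so that the number $l_j$ of links
from $(a,j-1)$ to $(a+1,j+1)$ is least. If $l_j>0$, then all cells above
$(a,j-1)$ and all cells below $(a+1,j+1)$ are used by links between these two
columns, and no link uses two of them. Otherwise we could reroute and lower
$l_j$. Hence $l_j\le\max(\pi_j,0)\le\tau_{aj}$.

These inequalities, with $\tau_{a1},\tau_{an}\ge0$, are Hall's condition for
pairing each cell of row $a+1$ that is not linked to row $a$ with a cell of row
$a$, strictly to its left, that is not linked to row $a+1$. Let $\Delta,\Gamma$
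be the minors through a pair of cells. Replace $\Delta\Gamma$ by
$\Delta\Gamma-\Delta'\Gamma'$, where the prime interchanges rows $a$ and $a+1$.
This difference is $a$-invariant, and it is pointed at the same matrix as
$\Delta\Gamma$. The unpaired minors are already $a$-invariant. So the new product
is the required element of $J$.

Conversely, let $f\in J$ be $a$-invariant and pointed at $M$. Let $g$ be the
coefficient in $f$ of the part of $x^M$ outside rows $a$ and $a+1$. To reach $g$,
remove the rows below $a+1$ as in lemma \ref{lem:peel}. The result is still
pointed, so after a half-turn we can remove the rows above $a$ in the same way.
By $(*)$, $\ord_{E_j}g\ge\pi_j$.

The polynomial $g$ involves only two rows. So it is divisible by the $\pi_j$th
power of the $2\times2$ minor on the columns $E_j$, whenever $\pi_j>0$. Both $g$
and the quotient are $a$-invariant. The standard monomial basis shows that the
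leading exponent of any $a$-invariant polynomial in these two rows has all
$\tau_{aj}\ge0$. For $g$ this gives $\tau_{aj}\ge0$, and for the quotient it
gives $\tau_{aj}\ge\pi_j$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:hives}]
Let $x^M$ be a leading monomial of $W$. Then $\sigma\ge0$ by lemma
\ref{lem:peel}. By lemmas \ref{lem:rows} and \ref{lem:combine}, some $f\in W$ is
pointed at $M$. Lemma \ref{lem:rows} now gives (H1) and (H2). Lemma
\ref{lem:peel}, applied to $f$ and to its half-turn, gives (H3).

Conversely, let $M$ be an integral folded hive. Each condition in
(\ref{eq:short}) is satisfied by some element of $J$ with leading monomial $x^M$.
For $a$-invariance this is lemma \ref{lem:rows}, and for $E_1$ it is lemma
\ref{lem:build}. For $E_n$, apply lemma \ref{lem:build} to the half-turn of $M$,
make the result pointed using lemmas \ref{lem:rows} and \ref{lem:combine}, and
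turn it back. Repeated use of lemma \ref{lem:combine} then gives an element of
$W$ with leading monomial $x^M$.

So the integral folded hives are exactly the leading exponents of $W$, and their
number is $\dim W=\Fus$.
\end{proof}

\end{document}
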